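\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Hy{\mathbf H^2}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\g{\mathfrak g}
\def\eps{\varepsilon}
\def\pgl{\mathrm{PGL}(2,\R)}
\def\psl{\mathrm{PSL}(2,\R)}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Ergodic mapping class group actions from non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed non-orientable surface of genus $k$. Its Teichm\"uller space is one component of the variety of representations of $\pi_1(N)$ in $\pgl$ which reverse the orientation exactly along one-sided curves. We prove that, for $k\geq5$, the mapping class group acts ergodically on every other component. This is the non-orientable form of a conjecture of Goldman.

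The main step answers a question of Bowditch for faithful representations. For $k\geq4$, a faithful representation in this variety which sends every two-sided simple closed curve to a hyperbolic element is Fuchsian.
\end{abstract}

\maketitle

\section{Introduction}

Penner's $\lambda$-lengths describe Teichm\"uller space as the positive part of an algebraic variety, on which mapping classes act algebraically. Dupont and Palesi \cite{DP} carried this description over to non-orientable surfaces. The $\lambda$-length of a closed curve is the absolute value of the trace of its holonomy in $\pgl$, and relations between $\lambda$-lengths come from trace identities whose signs are constant on Teichm\"uller space. For a closed non-orientable surface $N$ of genus $k$, the holonomy is \emph{type-preserving}: it reverses the orientation of the hyperbolic plane exactly along one-sided curves. Palesi \cite{Pa12} showed that, up to conjugation, type-preserving representations form $k-1$ components, indexed by an Euler class $0\leq e\leq k-2$. Teichm\"uller space is the component $e=k-2$, where the mapping class group acts properly. On the other components the same identities hold but their signs vary, and the dynamics has remained unknown.

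For closed orientable surfaces, Goldman \cite{Go06} conjectured that the action on the non-Teichm\"uller components is ergodic. Bowditch \cite[Question C]{Bow} asked whether a non-Fuchsian representation must send some simple closed curve to a non-hyperbolic element. March\'e and Wolff \cite{MW} related the two problems and treated genus two. Recent progress in the orientable case includes the work of Lin \cite{Lin} on branched developing maps and Euler class zero, of Wan \cite{Wan} on small Euler classes, of Deroin and Tholozan \cite{DT} on surfaces with one branch point, and the case of discrete representations \cite{Disc}. Maloni, Palesi and Yang \cite{MPY} posed both problems for type-preserving representations of non-orientable surfaces and studied the thrice-punctured projective plane using signed $\lambda$-lengths. There, as for punctured orientable surfaces \cite{Yang,Ryu}, Bowditch's question has a negative answer. We know of no earlier result on either problem for closed non-orientable surfaces of genus at least four. Passing to the orientation double cover does not help: the lifted representations form a null set, and most simple curves upstairs do not project to simple curves.

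We prove in Theorem \ref{thm:bowditch} that, for $k\geq4$, a faithful type-preserving representation which sends every two-sided simple closed curve to a hyperbolic element is Fuchsian. Thus, among faithful representations, Teichm\"uller space is cut out by the inequalities $\lambda(\gamma)>2$.

We prove in Theorem \ref{thm:ergodic} that, for $k\geq5$, the mapping class group acts ergodically on every component $0\leq e\leq k-3$. Some restriction on the genus is needed. In genus three there is a unique one-sided curve with orientable complement, and its $\lambda$-length is an invariant function. We leave open ergodicity in genus four, and Bowditch's question for non-faithful representations.

The proof of Theorem \ref{thm:bowditch} has three parts. In Section \ref{sec:twists} we follow trace identities along Dehn twists and show that, under its hypothesis, no simple curve can have almost trivial holonomy. The exchange relation for one-sided curves takes the place of the missing twist across a crosscap. In Section \ref{sec:branched} we use a shortest spine, in the spirit of Nielsen reduction, to obtain a branched hyperbolic structure, and we show that these structures form a compact set. The existence statement is a non-orientable counterpart of Lin's theorem. In Section \ref{sec:fuchsian} we show that such a compact set is empty, by moving branch points as in \cite{Tan,CDF}.

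Finally, Section \ref{sec:ergodic} deduces ergodicity by the method of twist flows, which goes back to Goldman and was developed in \cite{GX,MW} and, for non-orientable surfaces and $\mathrm{SU}(2)$, in \cite{Pa11}.

\section{Preliminaries}

\subsection{Curves and subsurfaces}
Throughout, $N$ is a closed non-orientable surface of genus $k\geq4$, with fundamental group $\pi$. We fix an orientation of its universal cover. A \emph{curve} is a simple closed curve which does not bound a disc. A \emph{subsurface} is a component, of negative Euler characteristic, of the surface obtained by cutting $N$ along disjoint curves. Instead of cutting along the boundary of a M\"obius strip we always cut along its core $\beta$. This creates a single boundary circle $\beta^2$, called a \emph{crosscap circle}. A \emph{decomposition} is a family of disjoint curves which cuts $N$ into pairs of pants.

\subsection{The character variety}
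We represent elements of $\pgl=\mathrm{Isom}(\Hy)$ by matrices of determinant $\pm1$, and write $\g$ for its Lie algebra. Let $w_1:\pi\to\{\pm1\}$ be the orientation character, and let $\cR$ be the variety of representations $\rho:\pi\to\pgl$ with $\det\rho=w_1$. The \emph{length} of a curve is the translation length of its image.

Let $\cR^*\subset\cR$ be the open set where $H^0(\pi,\g\otimes w_1)=0$. By Poincar\'e duality, this is the set where the Zariski tangent space has dimension $3k-3$, and it is a manifold. It contains every representation for which the images of two-sided elements do not all commute. Non-elementary representations modulo conjugation form a manifold $\cX$. We use the Lebesgue measure class on $\cR^*$ and on $\cX$.

The \emph{Euler class} $e(\rho)$ is the signed area of an equivariant map to $\Hy$, divided by $2\pi$. It is defined in the same way for a subsurface with hyperbolic boundary holonomy, by sending the boundary to the axes. It is additive, and M\"obius strips contribute zero. One has $|e(\rho)|\leq k-2$, with equality for Fuchsian representations. We denote by $\cX_e$ the part of $\cX$ where $|e(\rho)|=e$.

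\subsection{Small subsurfaces}
We use the following results of Goldman on oriented surfaces \cite{Go88,Go03}.
\begin{enumerate}
\item[(G1)] Consider a pair of pants with hyperbolic boundary holonomies $W,B,B'\in\mathrm{SL}(2,\R)$, where $WBB'=I$. If $\tr W\tr B\tr B'<0$, it is Fuchsian, of Euler class $\pm1$. Otherwise its Euler class is zero.
\item[(G2)] If all curves in a one-holed torus, including the boundary, are hyperbolic, then the trace $\kappa$ of the commutator satisfies $\kappa<-2$ or $\kappa\geq18$.
\item[(G3)] For a compact oriented surface of negative Euler characteristic with boundary, the representations in $\psl$ with hyperbolic boundary and given Euler class form a connected set.
\end{enumerate}

\begin{defi}
We denote by $\cH$ the set of faithful $\rho\in\cR$ which send every two-sided curve to a hyperbolic element.
\end{defi}

For $\rho\in\cH$, one-sided curves are sent to glide reflections, and the restriction to any pair of pants is irreducible.

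A matrix $D$ of determinant $-1$ satisfies $D^2=(\tr D)D+I$. Consider a two-holed projective plane, cut along a one-sided curve with holonomy $D$, so that the boundary holonomies are $C$ and $W=CD^2$. It contains exactly one other one-sided curve, with holonomy $D'=CD$. Replacing the first curve by the second is called a \emph{flip}. We have the exchange relation
\begin{equation}\label{eq:flip}
\tr D\,\tr D'=\tr W-\tr C,\qquad \tr D^2=(\tr D)^2+2 .
\end{equation}

\begin{lem}\label{lem:klein}
Let $\rho\in\cH$. A one-holed Klein bottle of Euler class zero contains two disjoint one-sided curves whose crosscap circles are shorter than its boundary.
\end{lem}
\begin{proof}
Write the boundary holonomy as $W=D_1^2D_2^2$, so that $\tr W>2$, and choose signs so that $Z=D_1D_2$ has trace $z>2$. The matrices $D_1^{-1}Z^j$ are holonomies of one-sided curves, and consecutive ones are disjoint. Their traces $x_j\neq0$ satisfy
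$$x_{j+1}+x_{j-1}=zx_j,\qquad x_j^2+x_{j+1}^2-zx_jx_{j+1}=\tr W-2>0 .$$
Hence $x_j=P\lambda^j+P'\lambda^{-j}$ with $\lambda>1$ and $PP'<0$. So $x_jx_{j+1}<0$ for some $j$, and then $x_j^2$ and $x_{j+1}^2$ are less than $\tr W-2$.
\end{proof}

\subsection{Generic representations}
We call $\rho$ \emph{generic} if $\tr^2\rho(g)\neq4\det\rho(g)$ for all $g\neq1$. Such a representation is faithful, has no parabolic element in its image, and sends non-commuting elements to matrices without a common eigenvector.

\begin{lem}\label{lem:generic}
If $k\geq5$, almost every $\rho\in\cR^*$ is generic.
\end{lem}
\begin{proof}
Write $\pi=\langle d_1,\dots,d_k\mid d_1^2\cdots d_k^2\rangle$ and $D_i=\rho(d_i)$. If $D_k$ is a reflection, the other generators give a type-preserving representation in genus $k-1$. These form a set of dimension at most $\max(3k-6,2k-1)$, the second number accounting for elementary ones. Adding $2$ for the reflection gives less than $3k-3$, so this case is negligible.

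Otherwise $D_k$ is proportional to $\epsilon(D_1^2\cdots D_{k-1}^2)^{-1}-I$ for a sign $\epsilon$, and $D_1,\dots,D_{k-1}$ are local coordinates. Each function $\tr^2\rho(g)/\det\rho(g)$ is rational in these coordinates. It is therefore enough to find, for both signs, one generic complex solution of $D_1^2\cdots D_k^2=\epsilon I$ with $\det D_i=-1$ and $\tr D_k\neq0$.

We use the standard argument for amalgams \cite{Sha}. The group $\pi$ is the amalgam of $\langle d_1,d_2\rangle$ and $\langle d_3,\dots,d_k\rangle$ over $\langle d_1^2d_2^2\rangle$. Take very general representations of the two free factors. After applying an automorphism of $\mathbb C$ to one of them and conjugating, $D_1^2D_2^2=\epsilon(D_3^2\cdots D_k^2)^{-1}$ is diagonal. Elements of a factor outside the amalgamated subgroup then have non-zero off-diagonal entries. Conjugate the second factor by $\mathrm{diag}(\mu,\mu^{-1})$. The trace of a cyclically reduced word of length at least two is a non-constant Laurent polynomial in $\mu$, so a very general $\mu$ works.
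\end{proof}

\section{Relations along Dehn twists}\label{sec:twists}

In this section $(\rho_n)$ is a sequence in $\cH$. We omit the index $n$ and pass freely to subsequences. In particular, the topological type of a decomposition is independent of $n$. A decomposition is \emph{bounded} if its lengths are bounded. A curve is \emph{short} if its length tends to zero, and \emph{long} if its length is bounded below. The symbols $O,o,\lesssim,\asymp$ refer to $n\to\infty$. Our aim is the following statement.

\begin{prop}\label{prop:thin}
Let $Y$ be a subsurface whose boundary circles are short and come from a bounded decomposition. If $\rho_n$ converges on $\pi_1(Y)$, then no boundary circle has trivial limit holonomy.
\end{prop}

\subsection{Four-holed spheres}
A \emph{marked sphere} is a union $\Sigma$ of two distinct pairs of pants $Q,Q'$ of a decomposition, glued along a two-sided curve $\omega$, together with standard generators oriented as the boundary of a lift of $\Sigma$. We denote their images by $C,A,B,B'$, with $CABB'=I$. Here $C$ and $A$ correspond to the boundary circles $\gamma$ and $\alpha$ of $Q$, and $W=CA$ corresponds to $\omega$. We choose $C,W,B$ with positive traces, and write $l$ and $2w$ for the lengths of $\gamma$ and $\omega$.

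Let $X$ be the traceless part of $C$, and put $X_m=W^mXW^{-m}$. In a basis where $W=\mathrm{diag}(e^w,e^{-w})$, write
$$X=\begin{pmatrix}s&c_+\\c_-&-s\end{pmatrix},\qquad B=\tau I+\begin{pmatrix}t&b_+\\b_-&-t\end{pmatrix},\qquad \tr B'=2\tau' .$$
Put $\xi^+=c_+b_-$ and $\xi^-=c_-b_+$. They are non-zero by irreducibility. Direct computation gives
\begin{gather}
\tr XW=2s\sinh w=2\cosh(l/2)\cosh w-\tr A,\qquad t\sinh w=\tau'-\tau\cosh w,\label{eq:st}\\
\xi_m:=\tr X_mB=2st+\xi^+e^{2mw}+\xi^-e^{-2mw},\label{eq:xi}\\
\xi^+\xi^-=\bigl(s^2-\sinh^2(l/2)\bigr)(t^2-\tau^2+1).\label{eq:prod}
\end{gather}
The numbers $y_m=\tr(W^mCW^{-m}B)$ and $z_m=\tr(W^mCW^{-m}B')$ are traces of two-sided curves, so they lie outside $[-2,2]$. We have $y_m=2\tau\cosh(l/2)+\xi_m$ and
\begin{equation}\label{eq:z}
z_m=2\tau'\cosh(l/2)-2s(\tau\sinh w+t\cosh w)-\xi^+e^{(2m-1)w}-\xi^-e^{-(2m-1)w}.
\end{equation}

In the next lemma, norms are taken in a basis where $(W,B)$ converges.

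\begin{lem}\label{lem:steps}
Assume that $\omega$ is short, that $(W,B)$ converges to an irreducible pair, and that $l+|\tr XW|=o(\eta)$ for some positive sequence $\eta$. Then, uniformly in $m$,
$$\|X_m\|\lesssim|\xi_m|+o(\eta),\qquad \xi_{m+1}-\xi_m=o(\eta+|\xi_m|).$$
\end{lem}
\begin{proof}
We have $W\to I+U$ with $U$ nilpotent, and $\tr UB$ has a non-zero limit by irreducibility. The quantities $\det X_m$ and $\tr X_mW$ do not depend on $m$. So if $\|X_m\|\gtrsim\eta$, any limit of $X_m/\|X_m\|$ is nilpotent and orthogonal to $U$ for the trace form, hence a multiple of $U$. Both estimates follow, since $I+U$ commutes with $U$.
\end{proof}

\begin{defi}
A \emph{state} is a decomposition together with a marked sphere in which $Q'$ is Fuchsian. Its \emph{size} is $\eps=|\tr XW|+|\tr XB|+|\tr XB'|$. Its \emph{weight} is the sum of $|\tr|$ over the curves of the decomposition other than $\omega$, one-sided curves being replaced by their squares.
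\end{defi}

For states with bounded decompositions, $(W,B)$ stays, up to conjugation, in a compact set of irreducible pairs. The traceless parts of $W,B,B'$ then form a basis of $\g$, so $\eps\asymp\|X\|$ and $l\lesssim\eps$.

\begin{lem}\label{lem:short}
Consider marked spheres with bounded decompositions. Assume that $Q$ has Euler class zero and short boundary, and that $\omega$ is its longest boundary circle. Then $Q'$ is Fuchsian, and there are states with bounded decompositions and sizes tending to zero.
\end{lem}
\begin{proof}
Put $p=s/\sinh w$, and let $r,r'\in[0,1]$ be the lengths of $\gamma,\alpha$ divided by $2w$. Up to errors $o(1)$, equations \eqref{eq:st} and \eqref{eq:prod} give
$$2p=1+r^2-r'^2,\qquad 2st=2p(\tau'-\tau),\qquad \xi^+\xi^-=(p^2-r^2)(\tau'-\tau)^2 .$$
In the limit, $p\in[0,1]$ and $p^2-r^2\leq\min(p,1-p)^2$. Consider the function
$$F(x)=2\tau+2st+\xi^+e^{2xw}+\xi^-e^{-2xw},\qquad x\in\R.$$
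Its range contains a half-line whose endpoint lies, up to $o(1)$, between $2\tau$ and $2\tau'$. Where $F$ is bounded we have $F'=O(w)$. So every bounded value of $F$ is attained up to $o(1)$ by some $y_m$, and then $z_m=2\tau+2\tau'-y_m+o(1)$ by \eqref{eq:z}.

If $\tau'>1$, then $F$ takes one of the values $0$ and $2\tau+2\tau'$. So $y_m$ or $z_m$ tends to zero for a suitable $m=m_n$, which is impossible. Hence $\tau'<-1$ and $Q'$ is Fuchsian.

Now $F$ takes one of the values $2\tau$ and $2\tau'$, up to $o(1)$. In the first case $\xi_m\to0$, so $X_m\to0$ by Lemma \ref{lem:steps}, and twisting $m$ times along $\omega$ gives the required states. In the second case $\tr(W^mAW^{-m}B)=z_m=2\tau+o(1)$, and we conclude in the same way after exchanging $\gamma$ and $\alpha$.
\end{proof}

\subsection{Dragging a boundary circle}
For a matrix $M$, put $q_M(v)=\det(v,Mv)$. Given a marked sphere, let $v_+$ and $v_-$ be unit expanding and contracting eigenvectors of $W$. Then
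\begin{equation}\label{eq:sign}
\xi^+=-q_X(v_-)\,q_B(v_+)/\det(v_+,v_-)^2 .
\end{equation}
We call the signs of $\tr B\cdot q_B(v_+)$ and of $\tr B'\cdot q_{B'}(v_+)$ the two \emph{signs of $Q'$}. Since $q_{B'}(v_+)=-e^{-w}q_B(v_+)$, they are opposite if $Q'$ has Euler class zero, and equal if $Q'$ is Fuchsian. In the latter case the common sign depends only on the Euler class, by connectedness, and changes with it, as one sees by conjugating with a reflection.

Let $Y$ be a subsurface on which $\rho_n$ converges to a non-elementary representation, with image $\Gamma$ and limit set $\Lambda\subset\R\mathrm P^1$. Suppose that a boundary circle $\gamma$ of $Y$ has holonomy $C\to I$. We may assume that $X/\|X\|$ converges to some $X_\infty$, and we put $q=q_{X_\infty}$. This non-zero quadratic form is not definite, and does not vanish identically on $\Lambda$.

The limit representation factors through the surface $\widehat Y$ obtained by filling in $\gamma$ with a disc. We can drag this disc along any fixed path in $\widehat Y$. The holonomy of a given curve is modified by inserting conjugates of $C^{\pm1}$, so it changes by $O(\|X\|)$. Dragging along a loop replaces $C$ by $gC^{\det g}g^{-1}$. Hence it replaces $q$ by a positive multiple of $q\circ g^{-1}$, where the limit $g\in\Gamma$ can be prescribed.

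\begin{lem}\label{lem:sign}
In this situation, consider a marked sphere with $Q\subset Y$ and first boundary circle $\gamma$. Assume one of the following:
\begin{enumerate}
\item[(a)] $Q'\subset Y$, and the limit representation is irreducible on $Q'$;
\item[(b)] $\omega$ is a long boundary circle of $Y$, and $Q'$ lies outside $Y$ and has bounded boundary lengths.
\end{enumerate}
Then each sign $\varsigma$ of $Q'$ satisfies $\varsigma q\leq0$ on $\Lambda$. In particular, $Q'$ is Fuchsian.
\end{lem}
\begin{proof}
By symmetry we consider the sign attached to $B$. Suppose that $\varsigma q>0$ somewhere on $\Lambda$. The limit $v$ of $v_-$ lies in $\Lambda$, and its orbit is dense there. After dragging we may assume that $\varsigma q(v)>0$. Then $\xi^+<0$ by \eqref{eq:sign}, so $y_m\to-\infty$ as $m\to+\infty$.

If $\omega$ is short, we are in case (a), and $y_0=2\tau+o(1)$. By Lemma \ref{lem:steps} with $\eta=1$, some $y_m$ lies in $(-2,2)$. This is a contradiction.

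Suppose that $\omega$ is long. Then $s\to0$, $t$ is bounded and $\xi^+\xi^-\to0$. So $y_m=2\tau+\xi^+e^{2mw}+o(1)$ whenever $|\xi^+|e^{2mw}\asymp1$. To reach a contradiction, it suffices to bring $\log|\xi^+|$ into a certain interval of fixed length modulo $2w$. Dragging multiplies $\xi^+$ by $(1+o(1))\,q(g^{-1}v)/q(v)$. In case (b) it does not change $W$ or $B$. In case (a) it changes $w$ by $O(\|X\|)$, which is negligible because the relevant $m$ are $O(|\log\|X\||)$.

It remains to see that the logarithms of the positive values $\varsigma q(gv)$, for $g\in\Gamma$, are dense modulo $2\lim w$. Any hyperbolic element of $\Gamma$ has a conjugate $g$ whose attracting point lies in $\{\varsigma q>0\}$ and whose repelling point is not $v$. Then $\log|q(g^jv)|=j\ell(g)+\mathrm{const}+o(1)$ as $j\to+\infty$, where $\ell$ is the translation length. Density follows because these lengths do not lie in a discrete subgroup of $\R$. Indeed, for hyperbolic $g_1,g_2\in\Gamma$ without common fixed point, $\ell(g_1^{j+1}g_2)-\ell(g_1^jg_2)$ tends to $\ell(g_1)$ without being eventually constant; see also \cite{Dal}.
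\end{proof}

\subsection{A descent}

\begin{lem}\label{lem:descent}
There is no sequence of states with bounded decompositions and sizes tending to zero.
\end{lem}
\begin{proof}
We claim that for every $L$ there is $\eps_0>0$ with the following property. A state of weight at most $L$ and size $\eps\leq\eps_0$ can be replaced by a state for the same representation and the same curve $\gamma$, of size at most $\eps/2$, whose weight is larger by at most $\sqrt\eps$. Iterating the claim keeps the weight bounded, and so contradicts $l\lesssim\eps$.

Suppose that the claim fails along a sequence of states with sizes $\eps\to0$. Then:
\begin{enumerate}
\item[($*$)] any state with the same $\gamma$, whose weight is larger by at most $O(\eps)$, has size $>\eps/2$.
\end{enumerate}

\emph{Step 1: moving $\gamma$ to a cusp.}
Take $Q$ and all pants with the same Euler class as $Q'$, and glue them along $\omega$ and along all the long curves, one-sided or not, which join them. Let $Y$ be the component containing $\Sigma$. After changing the marking by twists along long curves, $\rho_n$ converges on $Y$. The limit is the holonomy of a hyperbolic structure on $\widehat Y$, with geodesic boundary and cusps.

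Let $\varsigma$ be the sign of $Q'$. Lemma \ref{lem:sign}(a) gives $\varsigma q\leq0$ on $\Lambda$. If $Y$ had a long boundary circle, the pair of pants beyond it would have a different Euler class, so one of its signs would be $-\varsigma$. Dragging $\gamma$ next to this circle and applying Lemma \ref{lem:sign}(b) would give $q=0$ on $\Lambda$. So all boundary circles are short and $\Gamma$ is a lattice. It follows that $q$ is semi-definite. Thus $X_\infty$ is nilpotent and $l=o(\eps)$.

Let $v_0$ span the kernel of $X_\infty$. If $v_0$ is not a parabolic fixed point, then $\inf_{g\in\Gamma}\|gv_0\|=0$, and dragging $\gamma$ contradicts ($*$). So $v_0$ is parabolic, and we drag $\gamma$ next to the corresponding boundary circle of $Y$, which becomes $\alpha$. We obtain states which are \emph{cuspidal}, in the following sense: $\omega$ is short, $l+|\tr XW|=o(\eps)$, the size is $\asymp\eps$, and the weight has changed by $O(\eps)$.

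\emph{Step 2: cuspidal states satisfy $s<0$ and $|s|+l\lesssim\eps w$.}
Twisting along $\omega$ does not change the weight. By ($*$) and Lemma \ref{lem:steps}, $|\xi_m|\gtrsim\eps$ for all $m$, and $\xi_{m+1}-\xi_m=o(|\xi_m|)$. So $\xi_m$ has constant sign. It is unbounded, and if it were negative some $y_m$ would lie in $(-2,2)$. Hence $\xi_m\gtrsim\eps$ for all $m$, and $\xi^\pm>0$.

Since $Q'$ is Fuchsian, $-t\asymp1/w$. By \eqref{eq:prod}, $|s|>\sinh(l/2)$ and $\sqrt{\xi^+\xi^-}\leq|st|$. If $s>0$, then by \eqref{eq:xi} some $m$ satisfies
$$\xi_m\leq2|st|(\cosh w-1)\lesssim sw=o(\eps),$$
which is impossible. So $s<0$, and $0<2st<\xi_0\lesssim\eps$ gives the estimate.

\emph{Step 3: crossing $\alpha$.}
By Step 2 and \eqref{eq:st},
$$0<\tr A-\tr W\lesssim\eps w^2 .$$
So $Q$ has Euler class zero, its longest boundary circle is $\alpha$, and $\gamma$ is much shorter than the other two.

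If $\alpha$ is not a crosscap circle, it separates $Q$ from another pair of pants, which is Fuchsian by Lemma \ref{lem:short}. We use it as the new $Q'$, exchanging the roles of $\alpha$ and $\omega$. If $\alpha$ is a crosscap circle, we flip its core and keep $\omega$ and $Q'$. By \eqref{eq:flip}, the new crosscap circle has trace $2+(\tr W-\tr C)^2/(\tr A-2)$, which is less than $\tr W$ by a positive amount $O(\eps w^2)$.

In both cases the weight changes by $O(\eps w^2)$, and by \eqref{eq:st} the new state has $0<s\lesssim\eps w$. Then $|st|\lesssim\eps$ and $|\xi^+\xi^-|\lesssim\eps^2$, so $|\xi_m|\lesssim\eps$ for some $m$. After twisting $m$ times, the size is $\lesssim\eps$ by Lemma \ref{lem:steps}, and hence $\asymp\eps$ by ($*$). These states are cuspidal and have $s>0$, contradicting Step 2.
\end{proof}

\begin{corol}\label{cor:pants}
A bounded decomposition has no pair of pants of Euler class zero with short boundary.
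\end{corol}
\begin{proof}
Let $Q$ be such a pair of pants. By Lemmas \ref{lem:short} and \ref{lem:descent}, it suffices to arrange that its longest boundary circle is shared with another pair of pants. By (G2), $Q$ does not close up to a one-holed torus. If it closes up to a one-holed Klein bottle, by a gluing or by two crosscaps, we apply Lemma \ref{lem:klein}. The boundary of this Klein bottle does not bound a M\"obius strip, since $k\geq4$.

There remains the case where the longest circle is the only crosscap circle of $Q$, with holonomy $D^2$. By \eqref{eq:flip},
$$|\tr D\tr D'|<\max(\tr W,\tr C)-2\leq(\tr D)^2 .$$
So after a flip, one of the two other circles is the longest. They are not glued to each other, again because $k\geq4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thin}]
Suppose that $\gamma$ has trivial limit holonomy. If $Y$ has a second boundary circle, a pair of pants containing both contradicts Corollary \ref{cor:pants}. If $Y$ is a one-holed Klein bottle, its Euler class is zero, since $D_1^2D_2^2$ cannot tend to $-I$. Lemma \ref{lem:klein} then gives the same contradiction. By (G2), $Y$ is not a one-holed torus.

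So $Y$ properly contains a one-holed torus, whose limit satisfies $\kappa\leq-2$ or $\kappa\geq18$. Cut it along a curve with limit trace $x$. For the resulting pair of pants $Q'$, the trace of the commutator is $2+(\kappa-2)(\kappa+2-x^2)$. We can choose $x^2\neq\kappa+2$. Indeed, there are four curves with traces $x,y,z,xy-z$ of modulus at least $2$, and these cannot all have square $\kappa+2$ unless $\kappa=2$. Then $Q'$ is irreducible in the limit, and the limit on $Y$ is non-elementary.

Join $\gamma$ to the boundary of the torus by a pair of pants $Q$. By Lemma \ref{lem:sign}(a), $Q'$ is Fuchsian. We have found states with sizes tending to zero, contradicting Lemma \ref{lem:descent}.
\end{proof}

\begin{corol}\label{cor:nofix}
If $\rho$ lies in the closure of $\cH$, the image of a curve has no fixed point in $\Hy$.
\end{corol}
\begin{proof}
Being elliptic is an open condition. The identity and reflections are excluded by Proposition \ref{prop:thin}, applied to a component of the complement of the curve.
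\end{proof}

\section{Branched structures on non-orientable surfaces}\label{sec:branched}

\subsection{Branch points and their moves}
Let $Y$ be $N$ or a subsurface. A \emph{branched structure} on $Y$ consists of a conformal structure of finite type on its interior, a type-preserving representation $\sigma$ called the holonomy, and a non-constant $\sigma$-equivariant holomorphic map $f$ from the oriented universal cover to $\Hy$. The pulled-back metric is locally $\mathrm{CAT}(-1)$, and a branch point of order $j$ has cone angle $2\pi(j+1)$.

Suppose that all boundary holonomies are parabolic. Near a puncture, normalise the holonomy to be a unit translation of the upper half-plane. Then $e^{2\pi if}$ extends holomorphically with a simple zero, so the metric has a cusp. By Gauss--Bonnet, the area is $2\pi(|\chi(Y)|-j)$, where $j$ is the total order of branching.

We use two modifications, supported in a small disc around a branch point. Neither changes the holonomy or the total order.
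\begin{enumerate}
\item[(M1)] Composing $f$ on this disc with a compactly supported diffeomorphism of its image moves the branch point to any nearby developed position.
\item[(M2)] Suppose that a geodesic passes through the branch point with angles $(2i+1)\pi$ and $(2j+1)\pi$ on its two sides. We can replace the branch point by points of orders $i$ and $j$, displaced perpendicularly to these two sides, so that the geodesic becomes smooth. To do so, replace the first sector by an unbranched half-disc, slit it from an interior point to the circular boundary, and insert $i$ discs slit along the same segment. Do the same on the other side.
\end{enumerate}

\subsection{Shortest spines}

\begin{prop}\label{prop:exist}
Let $\rho\in\cH$. The closure of its orbit under homeomorphisms of $N$ and conjugation contains the holonomy of a branched structure on $N$.
\end{prop}
\begin{proof}
A \emph{spine} is a graph $\Theta\subset N$ whose complement is a disc. Consider $\rho$-equivariant maps from its preimage in the universal cover to $\Hy$ which are geodesic, possibly constant, on edges. We minimise the sum of the lengths of the edges over all spines and all such maps. We may assume that all vertices have valence at least three, so there are finitely many spines up to homeomorphism. A minimising sequence therefore converges, after applying homeomorphisms and isometries, to a map $f$ which is equivariant for some $\rho_\infty$ in the closure of the orbit. This map is minimal among all spines for $\rho_\infty$, since a competitor could be perturbed to the nearby representations.

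By Corollary \ref{cor:nofix}, the edges of length zero form a forest, and we contract them. Let $P$ be the polygon obtained by cutting $N$ along $\Theta$. We claim that $f$ is injective on $\partial P$. Suppose that two distinct points of $\partial P$ have the same image, and join them by an arc $c$ across $P$.

If they are the same point of $\Theta$, then $c$ is a simple closed curve whose holonomy has a fixed point. It does not bound a disc, because the part of $\Theta$ inside would have a vertex of valence one. This contradicts Corollary \ref{cor:nofix}.

If they are distinct points of $\Theta$, add $c$ as an edge of length zero. There are now two faces. The boundary of one of them is a cycle modulo $2$ containing $c$, so some other edge has different faces on its two sides. Deleting that edge gives a strictly shorter spine, a contradiction.

So $f(\partial P)$ bounds a polygon in $\Hy$. Extend $f$ to a homeomorphism from $P$ to this polygon, and then equivariantly. Since $\rho_\infty$ is type-preserving, all tiles are mapped with the same orientation, which we may take to be positive. Hence $f$ is a local homeomorphism across edges and a branched covering at vertices. We pull back the conformal structure of $\Hy$.
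\end{proof}

\subsection{Compactness}
Let $\mathcal L_L(Y)$ be the set of limits on $\pi_1(Y)$ of sequences in $\cH$ for which the boundary of $Y$ is short and the rest of $N$ has decompositions with lengths at most $L$. This set is closed. It is invariant under conjugation and under homeomorphisms of $Y$ fixing the boundary. By Proposition \ref{prop:thin}, its elements have parabolic boundary holonomies. For $Y=N$ it is the closure of $\cH$.

\begin{defi}
A branched structure on $Y$ is \emph{admissible} if it has at least one branch point and its holonomy lies in some $\mathcal L_L(Y)$.
\end{defi}

\begin{prop}\label{prop:compact}
There is no admissible structure on a subsurface $Y\neq N$. The admissible structures on $N$ form a compact set, up to homeomorphisms and isometries.
\end{prop}
\begin{proof}
We argue by induction on the number of curves needed to cut $Y$ into pants. Assume that no subsurface obtained by cutting $Y$ carries an admissible structure.

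We first show that the admissible structures on $Y$ with a given $L$ form a compact set. Take a sequence of them and uniformise the conformal structures. By the Schwarz lemma the maps $f_n$ are $1$-Lipschitz. Apply Deligne--Mumford compactness, on the orientation double cover if needed. After passing to a subsequence and changing markings, the lengths of a family of disjoint curves tend to zero, and the metrics converge on the complement. On each complementary component $Y'$, the maps and holonomies converge up to isometries. A diagonal argument shows that the limit holonomy lies in some $\mathcal L_{L'}(Y')$. The limit map is not constant, by Proposition \ref{prop:thin} or Corollary \ref{cor:nofix}.

If the family of curves were non-empty, these limits would be unbranched by induction, of total area $2\pi|\chi(Y)|$. But each $f_n$ has area at most $2\pi(|\chi(Y)|-1)$. So the family is empty, and the same bound on the area shows that the limit has a branch point. This proves compactness.

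Now let $Y\neq N$ and suppose that the compact set is non-empty. Fix a puncture and normalise its holonomy as above. Let $H(f)$ be the infimum of the heights $u$ such that the branch of $f^{-1}$ at this cusp extends to $\{\operatorname{Im}z>u\}$. It is positive, since otherwise $f$ would be injective. The function $H$ is upper semicontinuous. Indeed, if $f_n\to f$, the bounded functions $e^{2\pi if_n}$ converge uniformly near the puncture, so an inverse branch for $f$ gives one for $f_n$ on any slightly smaller horoball.

Choose $f$ maximising $H$. By completeness of the metric, there is a branch point at height $H(f)$ which is joined to the cusp by a vertical ray. Moving it up this ray by (M1) increases $H$, a contradiction.
\end{proof}

\section{Characterisation of Fuchsian representations}\label{sec:fuchsian}

\begin{theorem}\label{thm:bowditch}
Let $N$ be a closed non-orientable surface of genus $k\geq4$. A faithful type-preserving representation $\pi_1(N)\to\pgl$ which sends every two-sided simple closed curve to a hyperbolic element is Fuchsian.
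\end{theorem}

\begin{proof}
We show that $N$ has no admissible structure. The structure given by Proposition \ref{prop:exist} is then unbranched, so its holonomy is Fuchsian. Since Fuchsian representations form an open invariant set, the theorem follows.

Suppose that admissible structures exist. By Proposition \ref{prop:compact}, the pairs consisting of an admissible structure and a point $y\in N$ form a compact space. The metric and the set of branch points vary continuously on it. Let $h$ be the distance from $y$ to the set of branch points. A \emph{ray} of a point is a shortest path from this point to $y$. A \emph{loop of radius $r$} is the union of two rays of a point at distance $r\leq h$ from $y$ which make an angle at least $\pi$ there. This point, called the midpoint, may be a branch point.

Loops are local geodesics, so distinct loops are not homotopic and there are finitely many of them. List their radii as $r_1\leq r_2\leq\cdots$, completing the list with $+\infty$. Along a convergent sequence of pairs, distinct loops converge to distinct loops. So each $r_j$ is lower semicontinuous. We may therefore choose a pair which minimises $(r_1,r_2,\dots)$ in the lexicographic order, and which maximises $h$ among the minimisers. We have $h>0$, since a pair with $h=0$ has no loop.

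Let $b$ be a branch point at distance $h$ from $y$. Its rays meet no other branch point. Develop them from the image $x$ of a lift of $b$, and let $y_1,\dots,y_p\in\Hy$ be their endpoints. Two rays have an \emph{angle} at $b$, which is their distance in the circle of directions. They also have a \emph{developed angle} at $x$, which lies in $[0,\pi]$.

Consider a move (M1) or (M2) in a very small disc around $b$, with a much smaller displacement. It has the following two properties.
\begin{enumerate}
\item[(i)] A path to $y$ through the disc, starting from another branch point or from another midpoint, has length greater than $h$. So the other branch points remain at distance at least $h$, and the rays forming loops with other midpoints remain rays.
\item[(ii)] A shortest path to $y$ from a point near the centre of the disc is homotopic to one of the rays of $b$. So if this point has developed image $x'$, its distance to $y$ is at least $\min_i d(x',y_i)$.
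\end{enumerate}

\emph{Step 1: two rays of $b$ with developed angle less than $\pi$ have angle less than $\pi$.}
Otherwise, choose a counterexample with the smallest developed angle. Its angle is greater than $\pi$. No other ray develops strictly between the two, since it would make an angle less than $\pi$ with each of them, and then their own angle would equal their developed angle.

Move $b$ slightly along their developed bisector, or along their common direction if the developed angle is zero. The two perturbed rays have the same length $h'<h$. By (i) and (ii) they are still rays, and $h'$ is the new distance to the set of branch points. They still make an angle greater than $\pi$, so they form a loop of radius $h'$. All loops of radius less than $h$ persist. The list of radii has decreased, a contradiction.

\emph{Step 2: pushing $b$ away.}
By Step 1 the rays of $b$ have distinct developed directions. Consider the gaps between consecutive directions at $x$. When a gap is less than $\pi$, the two rays bound a sector of that same angle at $b$. If all gaps were less than $\pi$, these sectors would close up with total angle $2\pi$, which is impossible at a branch point.

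If some gap is greater than $\pi$, the rays lie in a sector of angle less than $\pi$, and $b$ is the midpoint of no loop. Move $b$ by (M1) along the bisector of this gap. By (ii), its distance to $y$ becomes greater than $h$.

If the largest gap is equal to $\pi$, then $b$ is the midpoint of exactly one loop, and the angles on its two sides are odd multiples of $\pi$. If there are further rays, they all lie on one side, whose angle is $\pi$. Apply (M2) to this loop. By (ii), the new branch points are at distance greater than $h$ from $y$, and the loop persists with the same radius.

Apply Step 2 to every branch point at distance $h$. All loops persist, so the new pair is again a minimiser. But $h$ has increased, a contradiction.
\end{proof}

\section{Ergodicity on the non-Teichm\"uller components}\label{sec:ergodic}

In this section $k\geq5$. A \emph{handle curve} is a two-sided curve which meets some two-sided curve exactly once. Any two handle curves are related by a homeomorphism. A two-sided curve which is not a handle curve is separating or has orientable complement.

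\subsection{Elliptic handle curves}

\begin{prop}\label{prop:handle}
A generic non-Fuchsian representation sends some handle curve to an elliptic element.
\end{prop}
\begin{proof}
We identify loops with their images. Suppose that all handle curves are hyperbolic. By Theorem \ref{thm:bowditch}, some two-sided curve $\gamma$ is elliptic, and it has infinite order. If possible, choose $\gamma$ with orientable complement.

Since $k\geq5$, on one side of $\gamma$ there is a one-holed torus $T$ whose boundary is not parallel to $\gamma$. On the other side there is a disjoint one-holed torus or one-holed Klein bottle, the latter being needed only if $\gamma$ separates. We join them to the two sides of $\gamma$ by disjoint arcs. The second subsurface contains two-sided simple loops $\beta_2$ with unbounded matrices. In a torus we obtain them by twisting along a handle curve. In a Klein bottle we take the squares of the one-sided curves in the proof of Lemma \ref{lem:klein}; the curve $Z$ used there is hyperbolic by the choice of $\gamma$.

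Let $\beta,\delta$ be standard generators of $T$ and let $\beta_1=\beta\delta^n$. Up to inverting $\beta_1$ or $\beta_2$, the loops $\beta_1\gamma^j\beta_2\gamma^{-j}$ represent simple curves which cross $\delta$ once. So they are all hyperbolic. Pass to $\mathrm{SU}(1,1)$, with $\gamma$ diagonal, and write $(\mu(M),\nu(M))$ for the first row of a matrix $M$. The traces of these curves are dense in an interval with centre $2\operatorname{Re}(\mu(\beta_1)\mu(\beta_2))$ and radius $2|\nu(\beta_1)\nu(\beta_2)|$. Hence
$$|\operatorname{Re}(\mu(\beta_1)\mu(\beta_2))|\geq|\nu(\beta_1)\nu(\beta_2)| .$$
Let both matrices tend to infinity. Since $|\mu|^2-|\nu|^2=1$, the argument of $\mu(\beta\delta^n)$ has the same limit modulo $\pi$ as $n\to+\infty$ and as $n\to-\infty$. Now $\mu(\beta\delta^n)=P\lambda^n+P'\lambda^{-n}$ with $\lambda$ real and $P,P'\neq0$. So all these numbers lie on one real line, which is not the imaginary axis. Therefore the non-zero traceless matrix
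$$M=\tr(\beta)\,\beta\delta-\tr(\beta\delta)\,\beta$$
has $\mu(M)=0$, and $\tr M\gamma=0$.

Let $K=\beta\delta\beta^{-1}\delta^{-1}$. Repeating the argument after twisting along $\partial T$ gives $\tr(K^jMK^{-j}\gamma)=0$ for all $j$. In an eigenbasis of $K$, the off-diagonal entries of $\gamma$ are non-zero by genericity. So $M$ is diagonal in this basis, and $\tr MK\neq0$. On the other hand, $\tr gK=(\tr K-1)\tr g$ for $g=\beta$ and for $g=\beta\delta$. This gives $\tr MK=0$, a contradiction.
\end{proof}

\subsection{Twist flows}
Let $u$ be a bounded measurable function on $\cR^*$, invariant under conjugation and under homeomorphisms of $N$. Let $\mathcal V_\rho\subset T_\rho\cR^*$ be the space of values at $\rho$ of smooth local vector fields which annihilate $u$ in the sense of distributions. It contains the coboundaries. If it is the whole tangent space, then $u$ is almost everywhere constant near $\rho$.

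For a two-sided curve $\beta$, let $H_\beta$ be the infinitesimal twist along $\beta$ by the traceless part of $\rho(\beta)$. It is locally an analytic vector field, defined up to sign and coboundaries. Under Poincar\'e duality, its pairing with a cocycle $v$ with values in $\g\otimes w_1$ is $\pm\tr(v(\beta)\rho(\beta))$.

\begin{lem}\label{lem:chain}
Let $\beta_0,\dots,\beta_j$ be two-sided curves such that consecutive ones meet exactly once. If $\rho(\beta_0)$ is elliptic, then $H_{\beta_j}(\rho)\in\mathcal V_\rho$.
\end{lem}
\begin{proof}
On the set where $\beta_0$ is elliptic, twisting by rotations defines a circle action $\Phi_t$. It acts by analytic automorphisms, so it preserves $\cR^*$. The Dehn twist rotates each orbit, by an irrational angle if the orbit contains a faithful representation. By Lemma \ref{lem:generic} and Fourier expansion along orbits, $u$ is invariant under $\Phi_t$. This proves the case $j=0$, and shows that $\Phi_t$ preserves the spaces $\mathcal V$.

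The trace of $\beta_1$ along the orbit is a linear combination of $\cos(t/2)$ and $\sin(t/2)$, so $\beta_1$ is elliptic for $t$ in a non-empty open set. For these $t$, induction gives $(\Phi_{-t})_*H_{\beta_j}(\Phi_t\rho)\in\mathcal V_\rho$. By analyticity this holds for $t=0$.
\end{proof}

Put $m=k-2\geq3$ and use the standard presentation
$$\pi=\langle a,b,c_1,\dots,c_m\mid aba^{-1}b^{-1}c_1^2\cdots c_m^2\rangle .$$
Let $\mathcal E\subset\cR^*$ be the open set where $\rho(a)$ is elliptic, $\rho(b)$ moves its fixed point, and all $\rho(c_i)$ are glide reflections. Let $\mathcal E'\subset\mathcal E$ be the subset where $\rho(c_1)$ and $\rho(c_2)$ have different axes. Its complement has codimension two.

\begin{lem}\label{lem:span}
For $\rho\in\mathcal E'$, we have $\mathcal V_\rho=T_\rho\cR^*$.
\end{lem}
\begin{proof}
Let $v$ be a cocycle with values in $\g\otimes w_1$ which pairs to zero with $\mathcal V_\rho$. We show that it is a coboundary. By Lemma \ref{lem:chain}, it pairs to zero with $H_a$, $H_b$ and $H_{ab}$. The pair $(\rho(a),\rho(b))$ is irreducible, so the corresponding three traces are local coordinates on the character variety of $\langle a,b\rangle$. After subtracting a coboundary, we have $v(a)=v(b)=0$.

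Let $c$ be one of the two-sided simple loops $c_1c_j$ with $j\geq2$, $c_2c_3$, and $c_1^2c_2c_3$. The curves $ac$, $abc$ and $b^{-1}c$ are simple, and each crosses $a$ or $b$ once. Since $m\geq3$, the curve $c$ is a handle curve in the complement of the torus $\langle a,b\rangle$. A band sum of $a$ with a dual curve of $c$ crosses both $b$ and $c$ once. So Lemma \ref{lem:chain} applies to $gc$ for $g=1,a,ab,b^{-1}$, and gives
$$\tr\bigl(v(c)\rho(c)\rho(g)\bigr)=0 .$$
These four matrices $\rho(g)$ span all $2\times2$ matrices, so $v(c)=0$.

It follows that $v(c_1^2)=0$. Write $g\cdot$ for the adjoint action, so that $v(c_ic_j)=v(c_i)-c_i\cdot v(c_j)$. The equations for $c_1^2$ and $c_1c_j$ show that all $v(c_j)$ are equal to one element fixed by $c_1$. The equation for $c_2c_3$ shows that it is also fixed by $c_2$. The two axes are different, so it is zero.
\end{proof}

\begin{lem}\label{lem:connected}
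The part of $\mathcal E'$ with a given Euler class is connected.
\end{lem}
\begin{proof}
It suffices to treat $\mathcal E$. If $\rho(a)$ has angle $\theta\in(0,2\pi)$ and $\rho(b)$ moves its fixed point by $r>0$, the commutator has trace $2+4\sin^2(\theta/2)\sinh^2(r/2)$. So it is hyperbolic, and the torus has Euler class zero. Squaring is a homeomorphism from glide reflections to hyperbolic elements. Hence $\rho\mapsto(\rho(c_i^2))_i$ maps $\mathcal E$ onto the space of representations of the $(m+1)$-holed sphere with hyperbolic boundary, preserving the Euler class.

This map is a fibre bundle with connected fibres. Indeed, for a given commutator, $r$ is determined by $\theta$, and the pair $(\rho(a),\rho(b))$ is parametrised by $\theta$, a twist angle along $a$, and a translation along the axis of the commutator. We conclude by (G3).
\end{proof}

\begin{theorem}\label{thm:ergodic}
Let $N$ be a closed non-orientable surface of genus $k\geq5$, and let $0\leq e\leq k-3$. The mapping class group of $N$ acts ergodically on $\cX_e$.
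\end{theorem}
\begin{proof}
Let $u$ be the indicator function of an invariant measurable subset of $\cX_e$, lifted to $\cR^*$. By Lemmas \ref{lem:span} and \ref{lem:connected}, it is almost everywhere constant on the part of $\mathcal E'$ with Euler class $e$.

By Lemma \ref{lem:generic} and Proposition \ref{prop:handle}, almost every representation with Euler class $\pm e$ is generic and has an elliptic handle curve. A homeomorphism takes this curve to $a$, and a conjugation adjusts the sign of the Euler class. The resulting representation lies in $\mathcal E'$. So countably many images of this part of $\mathcal E'$ cover almost all of $\cX_e$, and $u$ is almost everywhere constant there.
\end{proof}

\end{document}
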